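\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{notation}[subsection]{Notation}
\numberwithin{equation}{subsection}
\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\CC{\mathbb C}
\def\FF{\mathbb F}\def\AAA{\mathbb A}\def\HH{\mathbb H}
\def\calW{\mathcal W}\def\calU{\mathcal U}\def\calV{\mathcal V}
\def\calR{\mathcal R}\def\calE{\mathcal E}\def\calN{\mathcal N}
\def\Iw{\mathrm{Iw}}\def\ord{\mathrm{ord}}\def\wt{\mathrm{wt}}
\def\Spc{\mathrm{Spc}}\def\GL{\mathrm{GL}}\def\Hom{\mathrm{Hom}}
\def\Pol{\mathrm{Pol}}\def\Div{\mathrm{Div}}
\newcommand{\mat}[4]{\big(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\big)}

\begin{document}
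\title{The full range of the halo decomposition of the eigencurve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Liu, Wan and Xiao showed that over the annuli $|T|>1/p$ of weight space, the eigencurve of a definite quaternion algebra splits into pieces that are finite and flat over the base. We determine where such a splitting exists, for every prime and every tame level, and also for the Coleman--Mazur eigencurve: (a) it exists, with explicit slope bounds, over the complement of any neighborhood of the closure of the algebraic weights; (b) the individual pieces extend over all of weight space outside finitely many explicit disks; (c) over a connected domain containing an algebraic weight, the eigencurve has only finitely many irreducible components. In particular, the optimal radius of the boundary annuli is $1/p$ for odd $p$, and $1/8$ for $p=2$.
\end{abstract}
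\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The halo conjecture}
The eigencurve of Coleman and Mazur \cite{CM}, constructed in general level by Buzzard \cite{Bu07}, has infinite degree over weight space. The halo conjecture grew out of a question in \cite{CM} and a computation of Buzzard and Kilford \cite{BK}. Its first part predicts that near the boundary of weight space the curve falls apart into pieces of finite degree. For definite quaternion algebras, Liu, Wan and Xiao \cite[Theorem~1.3]{LWX} found such a decomposition over the annuli $|T|>1/p$. Diao and Yao \cite{DY} carried it over to modular curves, for odd $p$. It is suggested in \cite[Remark~1.6]{LWX} that the radius $1/p$ is optimal for odd $p$, and might be improved to $1/4$ for $p=2$.

In this paper we find all connected affinoid domains in weight space over which the eigencurve decomposes in this way.

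Let $p$ be a prime and $v$ the valuation with $v(p)=1$. Put $q=p$ for odd $p$, and $q=4$ for $p=2$. Weight space is a union of open unit disks $\calW_\omega$, indexed by the characters $\omega$ of the torsion subgroup of $\ZZ_p^\times$, with coordinate $T=\chi(\exp q)-1$. Let $\omega_0$ be the tautological character of that subgroup. For $r\in\ZZ$, the \emph{algebraic weight} $x^r$ lies in $\calW_{\omega_0^r}$ and has coordinate $T_r=\exp(rq)-1$. Classical forms of weight $r+2$ and Iwahori level lie above $x^r$.

We write $\Spc$ for either of the following spectral curves of $U_p$, with its weight map $\wt$ and its eigenvalue function $a_p$:
\begin{itemize}
\item the curve $\Spc_D$ of a definite quaternion algebra $D/\QQ$ split at $p$, of any tame level $K^p$;
\item the cuspidal Coleman--Mazur curve $\Spc_M$, of any tame level $\Gamma_1(M)$ with $p\nmid M$.
\end{itemize}
In the first case put $D_f=D\otimes\AAA_f$, and call $K^p$ \emph{neat} if $x^{-1}D^\times x\cap K^p\Iw_p=\{1\}$ for all $x\in D_f^\times$. Let $t=\#D^\times\backslash D_f^\times/K^p\Iw_p$; for $p=2$ and neat level this is half of the $t$ of \cite{LWX}. Let $r_\ord(\omega)$ be the dimension of the space of ordinary forms of weight $2$ and character $\omega$.

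Fix $\omega$ and an integer $\nu\geq v(q)$. For $x^r\in\calW_\omega$ consider the closed disk
\[
B_\nu(r)=\{\chi\in\calW_\omega:\ v(T-T_r)\geq v(q)+\nu-1\}.
\]
It depends only on $r$ modulo $\varphi(p^\nu)$, so there are $p^\nu/q$ such disks. Let $\Omega_\nu$ be their complement in $\calW_\omega$, and put
\[
\Theta_\nu=\prod_{0\leq r<\varphi(p^\nu),\ \omega_0^r=\omega}(T-T_r).
\]
The $\Omega_\nu$ increase with $\nu$ and exhaust the complement of the closure of the algebraic weights.

\begin{theorem}\label{T:A}
For every $p$, every tame level and every $\nu\geq v(q)$, the part of $\Spc$ above $\Omega_\nu$ is a disjoint union
\[
X_0\ \amalg\ X_{(0,1)}\ \amalg\ X_1\ \amalg\ X_{(1,2)}\ \amalg\ \cdots
\]
of (possibly empty) spaces finite and flat over $\Omega_\nu$. For $I=\{n\}$ or $(n,n+1)$ and $x\in X_I$,
\[
v(a_p(x))\in(p-1)\,v\big(\Theta_\nu(\wt(x))\big)\cdot I.
\]
For $\Spc_D$ of neat level we have $\deg X_0=r_\ord(\omega)$ and
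\begin{align*}
\deg X_n&=r_\ord(\omega^{-1}\omega_0^{2n-2})+r_\ord(\omega\omega_0^{-2n})&&(n\geq1),\\
\deg X_{(n,n+1)}&=p^\nu t-r_\ord(\omega^{-1}\omega_0^{2n})-r_\ord(\omega\omega_0^{-2n})&&(n\geq0).
\end{align*}
\end{theorem}

The proof is in Subsection~\ref{SS:A}. For odd $p$, the case $\nu=1$ is the theorem of \cite{LWX} and \cite{DY}. For $p=2$ and $\omega=\omega_0^a$, the first case $\nu=2$ already covers the annulus $|T-T_a|>1/8$ in place of $|T|>1/2$, and the slope intervals are half as long as in \cite{LWX}. This is the radius that Buzzard and Kilford found in tame level one.

A single piece can be followed much further, into the disks $B_\nu(r)$. Let $j=np^\nu$ with $n\geq1$, and define
\begin{gather*}
\calR^-=\{r:\ \omega_0^r=\omega,\ j+j/p\leq r<2j\},\qquad
\calR^+=\{r:\ \omega_0^r=\omega,\ 2j\leq r<(p+1)j\},\\
h_j=\prod_{r\in\calR^+}(T-T_r)\Big/\prod_{r\in\calR^-}(T-T_r),\qquad
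\delta_r=\Big\lfloor\frac{|r+1-2j|}2\Big\rfloor,\\
\calU_j=\big\{\chi\in\calW_\omega:\ v(T-T_r)<v(q)+\nu-1+\tfrac14\delta_r\ \text{ for all }r\in\calR^-\cup\calR^+\big\}.
\end{gather*}
Thus $\calU_j$ contains $\Omega_\nu$, and its complement consists of finitely many disks whose radii decay exponentially with $|r-2j|$.

\begin{theorem}\label{T:B}
Assume that $\nu\geq2$ if $p=3$, and $\nu\geq5$ if $p=2$. Above $\calU_j$, the loci
\[
v(a_p)<v(h_j\circ\wt)\qquad\text{and}\qquad v(a_p)=v(h_j\circ\wt)
\]
are open and closed in $\Spc$, and finite and flat over $\calU_j$. Above $\Omega_\nu$ they restrict to $X_0\amalg\cdots\amalg X_{(n-1,n)}$ and to $X_n$, respectively.
\end{theorem}

We prove this in Subsection~\ref{SS:B}, and use it in Subsection~\ref{SS:C} to obtain a converse to Theorem~\ref{T:A}.

\begin{theorem}\label{T:C}
Let $\calV\subseteq\calW_\omega$ be a connected admissible open subset containing an algebraic weight. Then the part of $\Spc$ above $\calV$ has only finitely many irreducible components. For $\calV=B_\mu(k)$ their number is $O(p^\mu)$, with a constant depending only on $p$ and the tame level.
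\end{theorem}

\begin{corollary}\label{C:D}
Suppose that $\Spc$ has infinite degree over $\calW_\omega$. (This holds for $\Spc_D$ of neat level, and for $\Spc_M$ unless $M\leq2$ and $\omega$ is odd.) For a connected affinoid subdomain $\calV\subset\calW_\omega$, the following are equivalent.
\begin{enumerate}
\item $\calV$ contains no algebraic weight.
\item $\wt^{-1}(\calV)$ is a disjoint union of spaces finite and flat over $\calV$.
\item $\wt^{-1}(\calV)$ has infinitely many irreducible components.
\end{enumerate}
Moreover, write $\omega=\omega_0^a$, and let $\varrho=1/p$ for odd $p$ and $\varrho=1/8$ for $p=2$. A decomposition as in (2) exists over the annulus $|T-T_a|>\varrho$, but not over $|T-T_a|\geq\varrho$.
\end{corollary}
\begin{proof}
Under (1), $\calV$ misses the closure of the algebraic weights, since it contains a disk around each of its classical points. By compactness it lies in some $\Omega_\nu$, and Theorem~\ref{T:A} gives (2). As the degree is infinite, (2) implies (3). Theorem~\ref{T:C} shows that (3) implies (1). Of the two annuli, the first is $\Omega_{v(q)}$ and the second contains $x^{a+\varphi(q)}$.
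\end{proof}

\begin{remark}
Some comments on the statements are in order.
\begin{enumerate}
\item The reduced eigencurve is of pure dimension one and finite over the spectral curve. So everything except the degree formulas holds for it as well.
\item Corollary~\ref{C:D} is sharp, but we do not expect the constant $\frac14$ in the definition of $\calU_j$ to be. The ghost series of \cite{BP} suggests the value $1$.
\item We do not improve the radius in \cite[Theorem~1.5]{LWX}, which concerns the exact slopes on the pieces $X_{(n,n+1)}$.
\end{enumerate}
\end{remark}

\begin{remark}
We compare with earlier work on the interior of weight space.
\begin{enumerate}
\item Bergdall and Pollack \cite[\S4]{BP} observed halos around every integer weight for their ghost series, a conjectural model for the slopes in the regular case. The function $h_j$ is modeled on the ratio of two consecutive ghost coefficients.
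\item Liu, Truong, Xiao and Zhao \cite{LTXZ} proved the ghost conjecture for $p\geq11$ and irreducible residual representations that are reducible and very generic at $p$. Wang \cite{Wa} treats further cases that are reducible at $p$. On those parts of the eigencurve, \cite{LTXZ} gives the entire Newton polygon, which is more than we obtain. It also gives the finiteness of the set of irreducible components over the whole weight disk, a question raised in \cite{CM}. Our results need no hypothesis on $p$ or on residual representations, and Theorem~\ref{T:C} holds over arbitrarily small disks.
\end{enumerate}
\end{remark}

\subsection{Idea of the proofs}
There are four main points.
\begin{enumerate}
\item We estimate $U_p$ on the removed disks rather than on $\Omega_\nu$. On $B_\nu(k)$, divided powers of level $\nu-1$ in the sense of Berthelot \cite{Be} give a lower bound polygon with slopes $m-\lfloor m/p^\nu\rfloor$.
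\item The maximum principle spreads this bound over $\Omega_\nu$, and shows that equality at one weight forces equality at all weights. Equality at one weight comes from Atkin--Lehner symmetry; this idea is taken from \cite{LWX}.
\item The principal minors of $U_p$ vanish at the weights in $\calR^\pm$, by a corank argument adapted from \cite{LTXZ}. A minor that vanishes to lower order than expected is so small, by (1), that it does not matter on $\calU_j$.
\item The least slope on an irreducible component over a disk cannot drop below its generic value. But $v(h_j)$ does drop near a pole of $h_j$. This forces every component to have a bounded least slope.
\end{enumerate}

\subsection{Structure of the paper}
Section~\ref{S:2} isolates the properties of automorphic forms that we use. Section~\ref{S:3} contains the basic estimate and the proof of Theorem~\ref{T:A}. Theorems~\ref{T:B} and~\ref{T:C} are proved in Section~\ref{S:4}. Section~\ref{S:5} shows that modular curves fit the same framework.

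\subsection{Notation}
Put $K=\GL_2(\ZZ_p)$ and $\Pi=\mat01p0$. Let $\Iw_{p^m}\subset K$ consist of the matrices that are upper triangular modulo $p^m$, and put $\calN=\Iw_p\Pi^\ZZ$. Let $\Pol_r$ be the space of polynomials in $z$ of degree at most $r$. A \emph{point} of weight space means a point of its Berkovich space over $\CC_p$. A \emph{Fredholm series} is an entire series in $X$ with constant term $1$, and its \emph{slopes} at a point are those of its Newton polygon.

\section{Automorphic forms and the $U_p$-operator}\label{S:2}

\subsection{The underlying module}
We work with a right $\ZZ[\GL_2(\QQ_p)]$-module $\HH$ and the following conditions.
\begin{itemize}
\item[(H1)] $\HH$ is free of finite rank $t$ over $\ZZ[\Iw_p]$.
\item[(H2)] Some power of the central element $p$ acts trivially. For each finite order character $\psi$ of $\QQ_p^\times$ with $\psi(p)=1$, the module $\HH\otimes\CC_p$ is isomorphic to its twist by $\psi\circ\det$.
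\item[(H3)] $\HH$ is free over $\ZZ[K]$, necessarily of rank $t_0=t/(p+1)$. It has a $\ZZ[\Iw_p]$-basis that is permuted by $\Pi$ up to the action of the central element $-1$.
\end{itemize}
We always assume (H1) and (H2). Condition (H3) is needed only in Section~\ref{S:4}.

\begin{lemma}\label{L:H}
The module $\HH=\ZZ[D^\times\backslash D_f^\times/K^p]$ satisfies (H1) and (H2) if $K^p$ is neat. It satisfies all three conditions if $K^p$ has the factor $1+l\mathrm M_2(\ZZ_l)$ at an odd prime $l\neq p$ where $D$ splits.
\end{lemma}
\begin{proof}
Neatness is (H1). Some power of $p$ lies in $K^p$, and the twist in (H2) is multiplication by the Dirichlet character $\psi$ composed with the reduced norm.

Now assume the condition at $l$. For $x\in D_f^\times$, the group $D^\times\cap xK^p\calN x^{-1}$ is finite modulo scalars. It is also torsion-free modulo scalars, as is $1+l\mathrm M_2(\ZZ_l)$. So it equals $Z=\QQ^\times\cap K^p$, which is generated by an element $\pm p^m$ with $m>0$. Hence $\HH$ is free over $\ZZ[\calN/Z]$. The translates of a basis by $\Pi^i$, $0\leq i<2m$, form a basis as in (H3). Similarly $D^\times\cap xK^pKx^{-1}=\{1\}$, so $\HH$ is free over $\ZZ[K]$.
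\end{proof}

\subsection{The characteristic power series}\label{SS:char}
In weight $\chi$, a matrix $g=\mat abcd$ acts on functions on $\ZZ_p$ by
\[
(f|g)(z)=\chi(cz+d)f\Big(\frac{az+b}{cz+d}\Big).
\]
Let $\chi$ take values in an affinoid algebra $\mathcal A$, and choose $m\geq1$ with $\chi(1+p^mz)\in\mathcal A\langle z\rangle$. The space of overconvergent forms is $\Hom_{\Iw_{p^m}}(\HH,\mathcal A\langle z\rangle)$. With $(\phi|g)(x)=\phi(xg^{-1})|g$, it carries the compact operator
\[
U_p\phi=\sum_{b=0}^{p-1}\phi\big|\mat p0{bp^m}1 .
\]
The series $\det(1-XU_p)$ does not depend on $m$: Shapiro's lemma trades the level for the radius of analyticity, and $U_p$ improves that radius (\cite[Lemma~4]{Bu04}, \cite[Remark~2.6]{LWX}).

Evaluating on a basis of $\HH$ turns $U_p$ into a finite matrix, whose entries are $\ZZ$-linear combinations of operators $|g$ with
\begin{equation}\label{E:shape}
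g\in\mat{p\ZZ_p}{\ZZ_p}{p^m\ZZ_p}{\ZZ_p^\times}.
\end{equation}
By \cite[Proposition~2.17 and Theorem~3.16]{LWX}, whose proofs use only this shape, the determinants are specializations of one Fredholm series
\[
C(X)=\sum_{N\geq0}c_NX^N,\qquad c_N\in\ZZ_p[[\ZZ_p^\times]].
\]
On $\calW_\omega$ we view $c_N$ in $\ZZ_p[[T]]$. For $p=2$, the two choices of $\omega$ give the same series modulo $2$. The spectral curve $\Spc_\HH$ is the zero locus of $C$, and $a_p=X^{-1}$.

We use the following criterion \cite[\S4, especially Corollary~4.3]{Bu07}. The zero locus of a Fredholm series is flat over the base. Let $h$ be an invertible function on the base, and suppose that the numbers of slopes $<v(h)$ and of slopes $=v(h)$ are the same at every point. Then the loci $v(a_p)<v(h)$ and $v(a_p)=v(h)$ are open and closed, and finite of those degrees.

\begin{remark}\label{R:reduce}
Suppose that the reduced zero locus of another Fredholm series is contained in $\Spc_\HH$. Then Theorems~\ref{T:A}--\ref{T:C} for $\Spc_\HH$ imply the same statements for that series, apart from the degree formulas. Indeed, the slope loci remain open, closed and finite, flatness is automatic, and the irreducible components are among those of $\Spc_\HH$.

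The forms of level $K^p$ are a direct summand of the forms of any smaller level. So for $\Spc_D$ it is enough, by Lemma~\ref{L:H}, to prove the theorems for $\Spc_\HH$.
\end{remark}

For $k\geq0$ and $\psi$ of conductor $p^2$, let $S_k(\psi)$ be the space of forms of weight $x^k\psi$ and level $\Iw_{p^2}$ with values in $\Pol_k$. It is stable under $U_p$ and has dimension $(k+1)pt$. The next statement is \cite[Proposition~3.22]{LWX} in the quaternionic case. We give the standard computation, which works for any $\HH$.

\begin{proposition}[Atkin--Lehner]\label{P:AL}
The slopes on $S_k(\psi^{-1})$ are the numbers $k+1-\alpha$, where $\alpha$ runs through the slopes on $S_k(\psi)$.
\end{proposition}
\begin{proof}
Let $\GL_2(\QQ_p)$ act on $\Pol_k$ in weight $x^k$. Then $S_k(\psi)$ consists of the $\phi\in\Hom(\HH,\Pol_k)$ with $\phi|u=\psi(d)^{-1}\phi$ for all $u=\mat abcd\in\Iw_{p^2}$. Put $U'\phi=\sum_{c=0}^{p-1}\phi|\mat1c0p$. The matrix $\mat01{p^2}0$ conjugates $U'$ into $U_p$ and exchanges $a$ and $d$. By (H2), the operator $U'$ on $S_k(\psi)$ is therefore conjugate to $U_p$ on $S_k(\psi^{-1})$. Now
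\[
\mat p0{bp^2}1\mat1c0p=p\,\mat{1-bcp}{c}{-b^2cp^2}{1+bcp}\mat10{bp}1,
\]
and $\sum_c\psi(1+bcp)^{-1}=0$ unless $b=0$. So $U'U_p$ is $p$ times the action of the central element $p$. That is, it is $p^{k+1}$ times a central operator of finite order.
\end{proof}

\section{Estimates for the Newton polygon}\label{S:3}

\begin{notation}\label{N:3}
Fix $\nu\geq v(q)$ and $j=np^\nu$ with $n\geq0$. Put
\begin{gather*}
Q=p^{\nu-1},\qquad\Phi=(p-1)Q\geq2,\qquad\gamma=1-1/\Phi,\qquad\lambda(m)=m-\lfloor m/p^\nu\rfloor,\\
e(N)=(p-1)\big(nN-\tfrac12n^2p^\nu t\big)\in\ZZ,\qquad\ell(N)=\tfrac{p^\nu-1}{p-1}\,e(N).
\end{gather*}
Let $B=B_\nu(k)$. The universal character on $B$ is $\chi(x)=x^k(x^\Phi)^s$, where $s$ is a coordinate identifying $B$ with the closed unit disk. Write $v_B$ for the valuation at the Gauss point of $B$. Since $v(T_r-T_k)=v(q)+v(r-k)$, we have
\begin{equation}\label{E:theta}
v_B(\Theta_\nu)=\frac{p^\nu-1}{p-1}.
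\end{equation}
Indeed, the left side is $p^{\nu-1}+(p^{\nu-2}+\cdots+1)$ for odd $p$, and $3\cdot2^{\nu-2}+(2^{\nu-2}-1)$ for $p=2$.

Define polynomials of degree $m$ by
\[
z^{[m]}=\frac{(pz)^m}{\lfloor m/Q\rfloor!},\qquad f_m=z^{[m]}\,(1-z^{-\Phi})^{\lfloor m/p^\nu\rfloor}.
\]
Let $R$ be the set of all series $\sum a_mz^{[m]}$ with $a_m\in\ZZ_p\langle s\rangle$. It is a ring containing $\ZZ_p[[pz]]$. It lies in $\QQ_p\langle s,z\rangle$, because $m-v(\lfloor m/Q\rfloor!)\geq\gamma m$.
\end{notation}

\begin{lemma}\label{L:PD}
\begin{enumerate}
\item We have $\chi(1+pz)\in R$. If $g$ is as in \eqref{E:shape} at level $\Iw_p$, then $f_m|g\in p^{\lambda(m)}R$ for all $m\geq0$.
\item We have $z^{[m]}=\sum_{m'\leq m}S_{m',m}f_{m'}$ with $v(S_{m',m})\geq\gamma(m-m')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $u=pz$, $l=\lfloor m/p^\nu\rfloor$ and $L=\lfloor m/Q\rfloor$, so that $v(L!)=l+v(l!)$.

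(1) Let $J$ be the ideal $(p,u^Q)$ of $\ZZ_p[[u]]$. Both $p^i/i!$ and $u^{Qi}/i!$ lie in $R$. By the binomial theorem, $y^i/i!\in R$ for every $y\in J$.

For $c'\in\ZZ_p$, the element $y=(1+c'u)^\Phi-1$ lies in $J\cap(u)$. Hence
\[
\chi(1+c'u)=(1+c'u)^k\sum_{i\geq0}s(s-1)\cdots(s-i+1)\frac{y^i}{i!}\in R,
\]
and so $\chi(cz+d)\in R$. Next, $w=(az+b)/(cz+d)$ lies in $\ZZ_p[[u]]$, and $w^p-w\in(p,u)$. Raising to the power $Q$ gives $w^{pQ}-w^Q\in J$. Therefore
\[
f_m|g=\frac{p^m}{L!}\,\chi(cz+d)\,w^{m-pQl}(w^{pQ}-w^Q)^l\in\frac{p^m\,l!}{L!}R=p^{m-l}R.
\]

(2) For $0\leq i\leq l$, the coefficient of $z^{[m-i\Phi]}$ in $f_m$ is
\[
\pm\binom li\,p^{i\Phi}\,\frac{(L-(p-1)i)!}{L!}.
\]
Since $L-(p-1)i\geq p(l-i)+i$, the factorial in the numerator has valuation at least $l-i+v((l-i)!)+v(i!)$. So the coefficient has valuation at least $i\Phi-i=\gamma\, i\Phi$. The unitriangular matrices obeying the bound in (2) form a group, and (2) follows.
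\end{proof}

By (1), we may compute $C$ on $B$ at level $\Iw_p$, even for $p=2$. Let $P$ be the matrix of $U_p$ in the basis of monomials $z^m$ in the $t$ copies of $\QQ_p\langle s,z\rangle$. Its index set has $t$ elements of each \emph{degree} $m\geq0$. For a finite set $A$ of indices let $P_A$ be the principal submatrix. Then
\begin{equation}\label{E:minors}
c_N=(-1)^N\sum_{\#A=N}\det P_A .
\end{equation}
Let $A_0$ be the set of indices of degree $<j$. A \emph{defect} of $A$ is an element of $A\setminus A_0$ or of $A_0\setminus A$. The \emph{distance} of an index of degree $m$ is $m-j$ if $m\geq j$, and $j-1-m$ otherwise. Let $\rho(A)$ be the sum of the distances of the defects of $A$.

\begin{proposition}\label{P:minor}
If $\#A=N$, then $v_B(\det P_A)\geq\ell(N)+\gamma\rho(A)$.
\end{proposition}
\begin{proof}
Write $\lambda(A)$ for the sum of $\lambda$ over the degrees of the elements of $A$. Let $\sigma=n(p^\nu-1)$. For an index of degree $m$ and distance $d$, we have $\lambda(m)-\sigma=\pm(d-\lfloor d/p^\nu\rfloor)$, with the plus sign for $m\geq j$ and the minus sign for $m<j$. Also $\lambda(A_0)=\sigma jt/2$ and $\ell(N)=\sigma(N-jt/2)$. Thus any set $A'$ of $N$ indices satisfies
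\begin{equation}\label{E:lambda}
\lambda(A')\geq\ell(N)+(1-p^{-\nu})\rho(A')\geq\ell(N)+\gamma\rho(A').
\end{equation}

Rescaling $z^m$ to $z^{[m]}$ does not change principal minors. By Lemma~\ref{L:PD}, the rescaled matrix is $P'\cdot\mathrm{diag}(p^{\lambda(m)})\cdot S$, where $P'$ has entries in $\ZZ_p\langle s\rangle$ and $S$ acts on each of the $t$ copies. By the Cauchy--Binet formula, $\det P_A$ is a finite sum of terms indexed by bijections $\pi:A\to A'$ that do not raise degrees. The term for $\pi$ has valuation at least
\[
\lambda(A')+\gamma\sum_{\alpha\in A}(\deg\alpha-\deg\pi\alpha).
\]
Give the indices in $A_0$ the negative of their distance. This signed distance is a non-decreasing, $1$-Lipschitz function of the degree, and its sum over $A$ differs from $\rho(A)$ by a constant. So the last sum is at least $\rho(A)-\rho(A')$. Now apply \eqref{E:lambda}.
\end{proof}

\begin{lemma}\label{L:tree}
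Let $c\in\ZZ_p[[T]]$ and $e\in\ZZ$. Suppose that $v_B(c)\geq e\,v_B(\Theta_\nu)$ for every disk $B=B_\nu(k)$ in $\calW_\omega$.
\begin{enumerate}
\item We have $v(c)\geq e\,v(\Theta_\nu)$ on $\Omega_\nu$.
\item If $c\bmod p$ has order $e\deg\Theta_\nu$ in $T$, then equality holds everywhere on $\Omega_\nu$ and at the Gauss point of each $B$. Otherwise it holds nowhere on $\Omega_\nu$.
\item If $v_B(c)=e\,v_B(\Theta_\nu)$ for some $B$, then $c$ has at most $e$ zeros in $B$. If it has exactly $e$, then equality holds on $\Omega_\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $c\neq0$. Let $\Sigma$ be the finite tree whose endpoints are the Gauss points of the disks $B$ and the Gauss point $\zeta_0$ of the unit disk. By Weierstrass preparation, $\eta=v(c)-e\,v(\Theta_\nu)$ is continuous and piecewise affine on $\Sigma$. It is nonnegative at all endpoints, since $v(\Theta_\nu)=0$ at $\zeta_0$.

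The zeros of $\Theta_\nu$ lie in the disks $B$. So at an interior point $\xi$ of $\Sigma$, the sum of the outgoing slopes of $\eta$ is minus the number of zeros of $c$ that retract to $\xi$. Hence $\eta$ attains its minimum at an interior point only if it is constant. It follows that either $\eta>0$ on the interior of $\Sigma$, or $\eta=0$ on $\Sigma$ and $c$ has no zeros in $\Omega_\nu$. The second case occurs exactly when $\eta$ vanishes near $\zeta_0$, which is the condition in (2).

A point of $\Omega_\nu$ outside $\Sigma$ lies in an open disk attached to an interior point $\xi$. On that disk $v(\Theta_\nu)$ is constant, and $v(c)\geq v(c(\xi))$ with equality if $c$ has no zero there. This proves (1) and (2).

Finally, the slope of $\eta$ as one leaves the Gauss point of $B$ along $\Sigma$ is $e$ minus the number of zeros of $c$ in $B$. Since $\eta\geq0$, this gives (3).
\end{proof}

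\subsection{Proof of Theorem~\ref{T:A}}\label{SS:A}

{\bf Step I:} A supporting line. By \eqref{E:theta}, \eqref{E:minors} and Proposition~\ref{P:minor}, Lemma~\ref{L:tree} applies to $c_N$ and $e(N)$. Let $\calE_n$ be the set of $N$ for which $c_N\bmod p$ has order $e(N)\deg\Theta_\nu$. At every point of $\Omega_\nu$ we get
\begin{equation}\label{E:line}
v(c_N)\geq e(N)\,v(\Theta_\nu),\quad\text{with equality if and only if }N\in\calE_n.
\end{equation}
The right side is affine in $N$, of slope $n(p-1)v(\Theta_\nu)$. The set $\calE_n$ is finite because $C$ is entire.

{\bf Step II:} We show that
\begin{equation}\label{E:touch}
\calE_n\neq\emptyset\qquad\text{and}\qquad\min\calE_n\leq jt\leq\max\calE_n.
\end{equation}
This is clear for $n=0$. For $n\geq1$ put $k=j/p-1$, and choose $\psi$ of conductor $p^2$ with $x^k\psi\in\calW_\omega$. For $p=2$ this requires $\omega=1$. That is no loss, because $\calE_n$ depends only on $C\bmod2$.

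At $x^k\psi$, each factor of $\Theta_\nu$ has valuation $1/(p-1)$ for odd $p$, and $2$ for $p=2$. So this weight lies in $\Omega_\nu$, and $(p-1)v(\Theta_\nu)=p^{\nu-1}$ there. The line in \eqref{E:line} then has slope $k+1$, and height $(k+1)jt/2$ at $N=jt$. The same holds at $x^k\psi^{-1}$, in its own weight disk. At each of the two weights, the first $jt$ slopes thus have sum at least $(k+1)jt/2$.

The spaces $S_k(\psi^{\pm1})$ have dimension $jt$. By Proposition~\ref{P:AL}, their slopes together have sum $(k+1)jt$. Hence both inequalities are equalities, and the classical slopes are the first $jt$ slopes. The Newton polygon at $x^k\psi$ therefore meets the line at $N=jt$, which proves \eqref{E:touch}.

So at every point of $\Omega_\nu$ there are exactly $\min\calE_n$ slopes less than $n(p-1)v(\Theta_\nu)$, and exactly $\max\calE_n$ slopes at most this value. The criterion of Subsection~\ref{SS:char}, with $h=\Theta_\nu^{n(p-1)}$, gives the decomposition.

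{\bf Step III:} The degrees, for $\Spc_D$ of neat level. Here we follow Step III of \cite[\S3.23]{LWX}. The multiplicity of the slope $0$ at any weight of $\calW_\omega$ is $r_\ord(\omega)$ \cite[Theorem~3.19 and Corollary~3.21]{LWX}. In particular $\max\calE_0=r_\ord(\omega)$, and for $p=2$ this does not depend on $\omega$.

Let $n\geq1$, and consider the slope $k+1$ at $x^k\psi$. Among the first $jt$ slopes, it occurs as often as the slope $0$ occurs at $x^k\psi^{-1}$, by Proposition~\ref{P:AL}. Among the later slopes, it occurs as often as the slope $0$ occurs at $x^{-k-2}\psi$. This is because $(d/dz)^{k+1}$ identifies the overconvergent forms modulo $S_k(\psi)$ with those of that weight, shifting slopes by $k+1$. Since $\omega_0^{2k+2}=\omega_0^{2n}$, we obtain
\[
\min\calE_n=np^\nu t-r_\ord(\omega^{-1}\omega_0^{2n-2}),\qquad
\max\calE_n=np^\nu t+r_\ord(\omega\omega_0^{-2n}).
\]
The degree formulas follow.\hfill$\Box$

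\section{The spectral curve near algebraic weights}\label{S:4}

\begin{notation}
We keep Notation~\ref{N:3}, with $n\geq1$. We assume (H3), and form the matrix $P$ using a basis as in (H3). Put
\[
m_r(N)=\begin{cases}N-(r+1)t_0,&r\in\calR^+,\\ p(r+1)t_0-N,&r\in\calR^-,\end{cases}
\qquad G_N=\prod_{r\in\calR^-\cup\calR^+}(T-T_r)^{m_r(N)}.
\]
The exponents may be negative. Note that $G_N=G_0h_j^N$.

Let $\calR_B$ be the set of $r\in\calR^-\cup\calR^+$ with $x^r\in B$. Its elements are given by $r+1=2j+\beta+i\Phi$, for a fixed $\beta\in(0,\Phi]$ and $-n\leq i<pn$. Those in $\calR^-$ are the ones with $i<0$. Therefore
\begin{equation}\label{E:count}
\sum_{r\in\calR_B}m_r(N)=(p-1)nN-t_0\Phi\Big(\frac{pn(n+1)}2+\frac{pn(pn-1)}2\Big)=e(N).
\end{equation}
So $v(G_N)=e(N)v(\Theta_\nu)$ on $\Omega_\nu$ and at the Gauss point of each $B$. Let $s_r=(r-k)/\Phi$ be the coordinate of $x^r$ in $B=B_\nu(k)$. On $B$ we then have
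\begin{equation}\label{E:G}
G_N=p^{\ell(N)}\cdot(\text{a unit of }\ZZ_p\langle s\rangle)\cdot\prod_{r\in\calR_B}(s-s_r)^{m_r(N)}.
\end{equation}
For $r\in\calR^+$ (resp.\ $r\in\calR^-$), let $k_r(A)$ be the number of elements of $A\setminus A_0$ (resp.\ $A_0\setminus A$) of distance at least $\delta_r$.
\end{notation}

The next lemma is a variant of the corank estimate of \cite{LTXZ}.

\begin{lemma}\label{L:corank}
If $\#A=N$ and $r\in\calR_B$, then $\det P_A$ vanishes at $s_r$ to order at least $m_r(N)-2k_r(A)$.
\end{lemma}
\begin{proof}
It suffices to bound the corank of $P_A$ in weight $x^r$. The matrices $1$ and $\mat011b$, $0\leq b<p$, represent $\Iw_p\backslash K$, and $\mat p0{bp}1=\mat011b\Pi$. So for $\phi\in\Hom_{\Iw_p}(\HH,\Pol_r)$,
\[
U_p\phi+\phi|\Pi=\Big(\sum_{g\in\Iw_p\backslash K}\phi|g\Big)\Big|\Pi .
\]
The inner sum lies in $\Hom_K(\HH,\Pol_r)$, which has dimension $(r+1)t_0$. Moreover $z^m|\Pi=(pz)^{r-m}$, so by (H3) the operator $|\Pi$ takes degree $m$ to degree $r-m$.

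Put $d_1=\lceil(r+1)/2\rceil$ and $d_2=\lfloor(r+1)/2\rfloor$. Consider the submatrix of $P$ with rows of degree $<d_1$ and columns of degree $<d_2$. The operator $|\Pi$ contributes nothing to it, so its rank is at most $(r+1)t_0$. If $A$ has $N_i$ elements of degree $\geq d_i$, it follows that
\[
\operatorname{rank}P_A\leq(r+1)t_0+N_1+N_2.
\]
For $r\in\calR^+$ we have $d_1\geq d_2=j+\delta_r$, so $N_i\leq k_r(A)$. For $r\in\calR^-$ we have $d_2\leq d_1=j-\delta_r$, so $N_i\leq N-d_it+k_r(A)$. As $(d_1+d_2)t=(r+1)(p+1)t_0$, the corank is at least $m_r(N)-2k_r(A)$ in both cases.
\end{proof}

\subsection{Proof of Theorem~\ref{T:B}}\label{SS:B}
We show that at every point of $\calU_j$,
\begin{equation}\label{E:line2}
v(c_N)\geq v(G_N),\quad\text{with equality if and only if }N\in\calE_n.
\end{equation}
Since $G_N=G_0h_j^N$, the theorem then follows from \eqref{E:touch} and the criterion of Subsection~\ref{SS:char}.

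On $\Omega_\nu$ this is \eqref{E:line}. So take a point $\chi\in B\cap\calU_j$, where $B=B_\nu(k)$. At $\chi$ we have $0\leq v(s-s_r)<\delta_r/4$ for all $r\in\calR_B$. In particular $\delta_r\geq1$ for these $r$.

{\bf Step I:} The minors with $\rho(A)>0$ are negligible. By Lemma~\ref{L:corank}, Proposition~\ref{P:minor} and \eqref{E:G}, the function
\[
\frac{\det P_A}{G_N}\prod_{r\in\calR_B}(s-s_r)^{2k_r(A)}
\]
is analytic on $B$, and its Gauss valuation is at least $\gamma\rho(A)$. Hence at $\chi$,
\begin{equation}\label{E:cost}
v\Big(\frac{\det P_A}{G_N}\Big)\geq\gamma\rho(A)-2\sum_{r\in\calR_B}k_r(A)\,v(s-s_r).
\end{equation}

We distribute the last sum among the defects. A defect of distance $d$ is counted for those $r\in\calR_B$ that satisfy $\delta_r\leq d$ and lie in a prescribed one of $\calR^+$ and $\calR^-$. If $d=0$ there is no such $r$. In general, if there are any, the corresponding $s_r$ are $b+1$ consecutive integers with $b\leq2d/\Phi$. Let $s_*$ be one of them nearest to $s$. Then $v(s-s_*)<d/4$, and $v(s-s_r)\leq v(s_*-s_r)$ for the others. So a defect of distance $d\geq1$ contributes less than
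\[
\frac d4+v(b!)\leq\frac d4+\frac{2d}{(p-1)\Phi}\leq\frac{\gamma d}2.
\]
The last inequality says that $(p-1)\Phi\geq2(p+3)$, which is our hypothesis on $\nu$. Thus the right side of \eqref{E:cost} is positive when $\rho(A)>0$. This applies also at the Gauss point of $B$.

{\bf Step II:} Let $F_N$ be the sum of $(-1)^N\det P_A/G_N$ over the finitely many $A$ with $\#A=N$ and $\rho(A)=0$. These $A$ have $k_r(A)=0$ for all $r\in\calR_B$, so $F_N\in\ZZ_p\langle s\rangle$. By Step I, $c_N/G_N-F_N$ has positive valuation both at $\chi$ and at the Gauss point of $B$. Let $\bar F_N\in\FF_p[s]$ be the reduction of $F_N$.

Suppose $\bar F_N=0$. Then $v(c_N)>v(G_N)$ at both points, and $N\notin\calE_n$ by Lemma~\ref{L:tree}(2).

Suppose $\bar F_N\neq0$. Then $v_B(c_N)=\ell(N)$, and $c_N/p^{\ell(N)}$ reduces to a nonzero constant times $\bar F_N\prod_{r\in\calR_B}(s-s_r)^{m_r(N)}$. By \eqref{E:count}, $c_N$ has $\deg\bar F_N+e(N)$ zeros in $B$. Lemma~\ref{L:tree}(3) now shows that $\bar F_N$ is constant and that $N\in\calE_n$. In particular $v(c_N)=v(G_N)$ at $\chi$. This proves \eqref{E:line2}.\hfill$\Box$

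\subsection{Proof of Theorem~\ref{T:C}}\label{SS:C}
We first treat a disk $B^*=B_\mu(k)$, where $\mu$ is large in terms of $p$ alone. Let $\zeta$ be its Gauss point, and put $\tau=1-p^{-\mu}$. For $\nu>\mu$ we have $\zeta\in\Omega_\nu$. Each disk $B_\mu(r)$ contains $p^{\nu-\mu}$ zeros of $\Theta_\nu$, so \eqref{E:theta} gives
\begin{equation}\label{E:zeta}
(p-1)\,v(\Theta_\nu(\zeta))=p^\nu\tau.
\end{equation}

Over a closed disk, a Fredholm series is a convergent product of irreducible Fredholm series, and these cut out the irreducible components of its zero locus (\cite[\S1.3]{CM}, \cite[\S4.2]{Co}). Let $F\neq1$ be such a factor of $C$ over $B^*$, and let $y$ be its least slope at $\zeta$.

{\bf Claim:} $y<64p^{\mu+1}\tau$.

Suppose not. Choose $\nu>\mu$ with $64p^\nu\leq y/\tau<64p^{\nu+1}$, and put $n=\lceil y/(\tau p^\nu)\rceil$ and $j=np^\nu$. Then $64\leq n\leq64p$. As $\tau\geq63/64$, we have
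\[
\tfrac{31}{32}j<y\leq j\tau=v(h_j(\zeta)).
\]

The domain $B^*\cap\calU_j$ is a disk with finitely many smaller closed disks removed, so it is connected. By Theorem~\ref{T:B}, the part of the zero locus of $F$ where $v(a_p)\leq v(h_j)$ is finite and flat over it. Its fiber at $\zeta$ is nonempty. So at every point of $B^*\cap\calU_j$, the series $F$ has a slope at most $v(h_j)$. On the other hand, each coefficient of $F$ has its least valuation at $\zeta$, so all slopes of $F$ on $B^*$ are at least $y$. Therefore
\begin{equation}\label{E:contra}
v(h_j)>\tfrac{31}{32}j\qquad\text{on }B^*\cap\calU_j.
\end{equation}

We now find a point that violates this. Since $\Phi/2\geq\varphi(p^\mu)$, there is an integer $r\equiv k\pmod{\varphi(p^\mu)}$ with
\[
r+1=2j-n\Phi+\beta,\qquad\Phi/4\leq\beta\leq3\Phi/4.
\]
Let $B=B_\nu(r)\subset B^*$, with the coordinate $s$ centered at $x^r$. Then $\calR_B$ consists of the $r_i=r+i\Phi$ for $0\leq i<(p+1)n$, with coordinates $s=i$, and $r_0\in\calR^-$. Using $n\Phi\geq j/2$, we find
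\[
\delta_{r_0}\geq(n-1)\Phi/2>j/5,\qquad\delta_{r_i}\geq\Phi/8-1\quad\text{for all }i.
\]
The number $\kappa=v\big(((p+1)n)!\big)$ is bounded in terms of $p$. As $\mu$ is large, we have $4\kappa<\Phi/8-1$ and $\kappa<j/100$. Take $\chi\in B$ with $v(s)=j/20$. Then $v(s-i)=v(i)\leq\kappa$ for $1\leq i<(p+1)n$, so $\chi\in\calU_j$. By \eqref{E:G},
\[
v(h_j(\chi))\leq n(p^\nu-1)-\frac j{20}+\kappa<\frac{96}{100}\,j.
\]
This contradicts \eqref{E:contra} and proves the Claim.

Apply \eqref{E:line}, \eqref{E:touch} and \eqref{E:zeta} with $\nu=\mu+1$ and $n=64$. They show that at $\zeta$ the series $C$ has at most $64p^{\mu+1}t$ slopes less than $64p^{\mu+1}\tau$. By the Claim, each irreducible factor accounts for at least one of them. So there are at most $64p^{\mu+1}t$ irreducible components over $B^*$.

Finally let $\calV$ be as in the theorem. It contains a disk $B^*$ as above. It suffices to show that every irreducible component $Y$ over $\calV$ meets $\wt^{-1}(B^*)$, since distinct components then contain distinct components over $B^*$. The weight map is flat, so $\wt(Y)$ contains a nonempty open set. Hence it meets $\Omega_\nu$ for some $\nu>\mu$. Connected subdomains of a disk have connected intersection, so $\calV\cap\Omega_\nu$ is connected; it also meets $B^*$. For some $I$, the curve $Y\cap X_I$ is nonempty. It is finite over $\calV\cap\Omega_\nu$ by Theorem~\ref{T:A}, so it maps onto this domain. Thus $Y$ meets $\wt^{-1}(B^*)$.\hfill$\Box$

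\section{The case of modular curves}\label{S:5}

It remains to place $\Spc_M$ inside a curve $\Spc_\HH$. We use partial modular symbols, following the idea of Diao and Yao \cite{DY}.

\subsection{Partial modular symbols}
Choose an odd prime $l\nmid Mp$, and let $K^p$ be the principal congruence subgroup of level $Ml$. For $x\in\GL_2(\AAA_f)/K^p$, let $\mathcal C_x$ be the set of cusps $c\in\mathbb P^1(\QQ)$ such that $x_l^{-1}c$ does not reduce to $\infty$ modulo $l$. It is a nonempty proper subset of $\mathbb P^1(\QQ)$, and $g\,\mathcal C_x=\mathcal C_{gx}$ for $g\in\GL_2^+(\QQ)$. Define
\[
\HH=\Big(\bigoplus_x\Div^0(\mathcal C_x)\Big)_{\GL_2^+(\QQ)},
\]
where the subscript denotes coinvariants. The group $\GL_2(\QQ_p)$ acts by right translation on $x$.

\begin{lemma}
This module satisfies (H1), (H2) and (H3).
\end{lemma}
\begin{proof}
Condition (H2) holds as in Lemma~\ref{L:H}. Let $Z=\QQ^\times\cap K^p$, and let $\Gamma$ be either
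\[
\big(\GL_2^+(\QQ)\cap xK^p\calN x^{-1}\big)/Z\qquad\text{or}\qquad\GL_2^+(\QQ)\cap xK^pKx^{-1}.
\]
By the condition at $l$, this is a torsion-free arithmetic Fuchsian group preserving $\mathcal C_x$.

The standard presentation of $\Gamma$ has one relation. Use it to eliminate the parabolic generator of one cusp class outside $\mathcal C_x$. This exhibits $\Gamma$ as the free product of a finitely generated free group and the stabilizers of representatives of $\Gamma\backslash\mathcal C_x$. The associated Bass--Serre tree has vertex set $\mathcal C_x$, and $\Gamma$ acts freely on its edges with finitely many orbits. The boundary map identifies the $1$-chains of this tree with $\Div^0(\mathcal C_x)$. So the latter is free of finite rank over $\ZZ[\Gamma]$.

Summing over the finitely many double cosets, we see that $\HH$ is free of finite rank over $\ZZ[\calN/Z]$ and over $\ZZ[K]$. We conclude as in Lemma~\ref{L:H}.
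\end{proof}

\subsection{Proof of the theorems for $\Spc_M$}
Identify $\CC$ with $\CC_p$. A cusp form $(f_x)$ of weight $r+2\geq2$ and level $K^p\Iw_p$ defines an element of $\Hom_{\Iw_p}(\HH,\Pol_r)$, by
\[
(x,\{c'\}-\{c\})\longmapsto\Big(\int_c^{c'}f_x(w)(z-w)^r\,dw\Big)\Big|x_p .
\]
This map commutes with $U_p$, and it is injective by the Eichler--Shimura theorem. On forms of level $\Gamma_1(M)\cap\Gamma_0(p)$, our $U_p$ is the conjugate of the classical operator by the Fricke involution. Hence $\Spc_\HH$ contains every classical point of $\Spc_M$ of that level.

Such points are Zariski dense in $\Spc_M$ \cite{CM,Bu07}. So the reduced space of $\Spc_M$ lies in $\Spc_\HH$, and Remark~\ref{R:reduce} gives Theorems~\ref{T:A}, \ref{T:B} and~\ref{T:C} for $\Spc_M$.\hfill$\Box$

\begin{thebibliography}{LTXZ}

\bibitem[BP]{BP} J. Bergdall and R. Pollack, Slopes of modular forms and the ghost conjecture. {\it Int. Math. Res. Not.} (2019), 1125--1144; {\tt arXiv:1611.03804}.

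\bibitem[Be]{Be} P. Berthelot, $\mathcal D$-modules arithm\'etiques I. Op\'erateurs diff\'erentiels de niveau fini. {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 29} (1996), 185--272.

\bibitem[Bu04]{Bu04} K. Buzzard, On $p$-adic families of automorphic forms. In {\it Modular curves and abelian varieties}, Progr. Math. {\bf 224} (2004), 23--44.

\bibitem[Bu07]{Bu07} K. Buzzard, Eigenvarieties. In {\it $L$-functions and Galois representations}, London Math. Soc. Lecture Note Ser. {\bf 320} (2007), 59--120.

\bibitem[BK]{BK} K. Buzzard and L. Kilford, The $2$-adic eigencurve at the boundary of weight space. {\it Compos. Math.} {\bf 141} (2005), 605--619.

\bibitem[CM]{CM} R. Coleman and B. Mazur, The eigencurve. In {\it Galois representations in arithmetic algebraic geometry}, London Math. Soc. Lecture Note Ser. {\bf 254} (1998), 1--113.

\bibitem[Co]{Co} B. Conrad, Irreducible components of rigid spaces. {\it Ann. Inst. Fourier} {\bf 49} (1999), 473--541.

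\bibitem[DY]{DY} H. Diao and Z. Yao, The halo conjecture for $\GL_2$. {\tt arXiv:2302.07987}.

\bibitem[LTXZ]{LTXZ} R. Liu, N. X. Truong, L. Xiao, and B. Zhao, Slopes of modular forms and geometry of eigencurves. {\tt arXiv:2302.07697}.

\bibitem[LWX]{LWX} R. Liu, D. Wan, and L. Xiao, The eigencurve over the boundary of weight space. {\it Duke Math. J.} {\bf 166} (2017), 1739--1787; {\tt arXiv:1412.2584}.

\bibitem[Wa]{Wa} L. Wang, The local and global ghost theorems in the non-generic case. {\tt arXiv:2609.16714}.

\end{thebibliography}
\end{document}
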